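# Immersions with bounded normal curvature in linear codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed $n$-manifold embeds in a Euclidean unit ball of dimension $O_\varepsilon(n)$ with normal curvature at most $\sqrt3+\varepsilon$. We also prove that every immersion of a closed $n$-manifold in $\mathbb R^{n+k}$ is regularly homotopic to an immersion into the unit ball whose normal curvature is bounded by a fixed polynomial in $n/k$. In particular, all closed $n$-manifolds, $n\ge2$, immerse in the unit $(2n-1)$-ball with curvature bounded by one absolute constant. Previously, a bound independent of $n$ required ambient dimension of order $n^2$, and the best bound in linear dimension was of order $\sqrt n$, even for tori. This answers several questions of Gromov.

## 1. Introduction

The *normal curvature* $\operatorname{curv}(F)$ of a smooth immersion $F\colon X^n\to\mathbb R^N$ is the supremum of $|\mathrm{II}(u,u)|$ over unit tangent vectors $u$. For a closed manifold $X$, let $\mathcal C_N(X)$ be the infimum of $\operatorname{curv}(F)$ over immersions into the closed unit ball $B^N$. Gromov's problem is to determine how a bound on $\mathcal C_N(X)$ constrains the topology of $X$.

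### Previous results

For large $N$ the critical constant is known. Gromov showed that $\mathcal C_N(X^n)<\sqrt3$ for every $X$ once $N\ge20n^2$ [G2, G3]. Petrunin [P1] showed that $\mathcal C_N(T^n)\ge\sqrt{3n/(n+2)}$ for all $N$. Further sharp lower bounds are due to Petrunin [P2], Chodosh–Li [CL] and Chow–Wan [CW]. Raffaelli [R] extended Petrunin's estimate to Riemannian domains. These lower bounds do not depend on the codimension.

Much less is known when $N$ is comparable to $n$. Following Gromov, let $\mathcal D(n,N)$ be the infimum, over length-expanding immersions $\mathbb R^n\to B^N$, of the supremum of the curvatures of the images of straight lines. One immerses closed manifolds in $B^N$ by composing such maps with strongly dilated Euclidean immersions. To my knowledge, the best previous general bounds are Gromov's [G2, 1.1.A]:

$$\mathcal D(n,N)\le\sqrt{\frac{3n}{n+2}}+C\frac n{\sqrt N}\quad(N\ge2n),\qquad \mathcal D(n,N)\le\frac{6n^{3/2}}{N-n}\quad(n<N<2n).$$

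In a prescribed regular homotopy class, his bound is $500n^{3/2}$ [G2, 1.1.G].

For $N=O(n)$, none of these improves on the order $\sqrt n$ of the Clifford torus. Gromov asks:

- whether $T^n$ immerses in $B^{2n}$ with curvature less than $\sqrt n$ [G3, §2];
- whether $\mathcal D(n,2n)=\sqrt n$ [G2, §1.1];
- whether $\mathcal C_{10l}((S^2)^l)=o(\sqrt l)$ [G2, §1];
- whether all $n$-manifolds embed in $B^{2n}$ with a universal curvature bound [G1].

He also suggests that tori may need ambient dimension of order $n^2$ to reach curvature $\sqrt3$ [G3, §2].

### New results

**Theorem A.** *There is an absolute constant $C$ with the following property. If $0<\varepsilon\le\frac12$ and $N\ge C\varepsilon^{-2}\log(2/\varepsilon)\,n$, then every closed $n$-manifold embeds in $B^N$ with normal curvature at most $\sqrt3+\varepsilon$. Moreover, $\mathcal D(n,N)\le\sqrt3+\varepsilon$.*

By Petrunin's inequality, $\sqrt3$ cannot be replaced by a smaller constant.

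**Theorem B.** *There are absolute constants $C,\alpha$ with the following property. Let $f\colon X^n\to\mathbb R^{n+k}$, $k\ge1$, be an immersion of a closed manifold. Let $\varphi\colon X\to\mathbb R^{n+k}$ be continuous and let $\delta>0$. Then $f$ is regularly homotopic to an immersion $F$ with*

$$|F-\varphi|\le\delta,\qquad \operatorname{curv}(F)\le\frac C\delta\Big(1+\frac nk\Big)^{\alpha}.$$

*Moreover, $\mathcal D(n,n+k)\le C(1+n/k)^\alpha$.*

Taking $\varphi=0$ and $\delta=1$ gives an immersion into the unit ball. Thus, in codimension proportional to the dimension, a sufficiently large constant curvature bound imposes no restriction on the manifold or on the regular homotopy class.

**Corollary C.** *There are absolute constants $C,\alpha$ such that the following hold for $n\ge2$ and $k\ge1$.*

1. *Every closed $n$-manifold immerses in $B^{2n-1}$, and embeds in $B^{2n+1}$, with curvature at most $C$. If it is orientable and $n\ge4$ is even, it embeds in $B^{2n}$ with curvature at most $C$.*
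2. *We have $\sqrt{(n-1)/k}-1\le\mathcal C_{n+k}(T^n)\le C(1+n/k)^\alpha$. Hence a sequence $\mathcal C_{n+k_n}(T^n)$ is bounded if and only if $\inf k_n/n>0$.*
3. *If $X^n$ is a product of spheres, then $X\times S^k$ immerses as a hypersurface in $B^{n+k+1}$ with curvature at most $C(1+n/k)^\alpha$.*

The lower bound in (2) is Gromov's scalar curvature argument [G1]. The new part is the converse: tori have bounded curvature whenever that argument allows it.

These results settle the first three questions above in large dimensions, since all three quantities are bounded. They settle the fourth for immersions, and for embeddings in the cases listed in (1).

I do not decide whether $\varepsilon=0$ is possible in linear dimension. The exponent $\alpha$ is not optimized, and Gromov's bounds remain better in very small codimension, such as $k=1$.

### Method

Gromov's maps of bounded curvature are orbits of torus actions. They correspond to almost Euclidean subspaces of $\ell_4^N$, whose dimension is $O(\sqrt N)$ [FLM]. This is the source of the quadratic dimension.

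We use instead a Gaussian random map $\mathbb R^{n+1}\to\mathbb R^{Cn}$. Its derivatives have the required size except on a sparse set. We restrict it to an almost horizontal graph that avoids this set. The decomposition of a sparse random set into separated islands follows an idea of Gács, in the form given by Durand–Romashchenko–Shen [DRS]. The use of an avoiding graph is inspired by Lipschitz percolation [DDGHS].

Theorem B needs two more constructions. One is a dimension-free version of Gromov's rolled bands [G2, §1.2]. The other is a corrugation in the spirit of Nash [N]. It compresses many coordinates at once and works even when the normal bundle has no nowhere-zero section.

## 2. Conventions and tools

The letter $C$ denotes absolute constants, which may change from line to line. **They never depend on a dimension.** Balls are closed.

We write $\partial_u^jF(x)=\frac{d^j}{dt^j}F(x+tu)|_{t=0}$ and $\|D^jF\|=\sup_{|u|=1}|\partial_u^jF|$. By polarization, for $j\le3$ this is equivalent to the multilinear operator norm up to an absolute constant. Our cutoff functions have the form $\chi(x)=\chi_0(|x|^2)$ with $\chi_0$ fixed. Their derivatives are therefore bounded independently of the dimension.

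Let $g$ be any Riemannian metric on $X$. The vector $\mathrm{II}(u,u)$ is the normal component of the $g$-Hessian $\nabla^2F(u,u)$. Hence

$$\operatorname{curv}(F)\le\sup_{u\ne0}\frac{|\nabla^2F(u,u)|}{|dF(u)|^2}.\tag{1}$$

The right side also bounds the curvatures of the images of $g$-geodesics.

For $Q\ge1$, call $F$ *$Q$-regular* if

$$Q^{-1}\le|dF(u)|\le Q,\qquad|\nabla^2F(u,u)|\le Q^2\qquad\text{whenever }|u|_g=1.$$

The right side of (1) is then at most $Q^4$. By the chain rule, the composition of a $Q$-regular map and a $Q'$-regular map is $2QQ'$-regular.

We use three standard facts. For a bounded subset $S$ of a Euclidean space, put $\gamma(S)=\mathbb E\sup_{s\in S}|\langle\xi,s\rangle|$, where $\xi$ is a standard Gaussian vector.

**(F1) Concentration** [BLM, Theorem 5.6]. If $Z$ is an $\ell$-Lipschitz function of a standard Gaussian vector, then $\mathbb P(Z>\mathbb EZ+t)\le e^{-t^2/2\ell^2}$ for $t>0$.

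**(F2) Matrix deviation** [V, Theorem 9.1.1]. If $A$ has $N$ rows and independent standard Gaussian entries, then
$$\mathbb E\sup_{s\in S}\big|\,|As|-\sqrt N|s|\,\big|\le C\gamma(S).$$

**(F3)** If $S$ is an $\ell$-Lipschitz image of a subset of a ball of radius $\rho$ in $\mathbb R^m$, then $\gamma(S)\le2\ell\rho\sqrt m+\sup_S|s|$. This follows from the Sudakov–Fernique inequality [V, Theorem 7.2.11], which gives $\mathbb E\sup_S\langle\xi,s\rangle\le\ell\rho\sqrt m$.

## 3. Wrapping $\mathbb R^n$ into a ball of dimension $O(n)$

**Proposition 1.** *There is an absolute constant $C_0\ge1$ with the following property. Let $0<\varepsilon\le\frac12$, $R\ge1$ and*
$$N\ge C_0\,nR^2\varepsilon^{-2}\log(2/\varepsilon).$$
*Then there is a smooth map $w\colon\mathbb R^n\to B^N$ such that, for all $x,y$ and all unit vectors $u,v$:*

*(a) $1-\varepsilon\le|\partial_uw(x)|\le1+\varepsilon$, $\ |\partial_u^2w(x)|\le\sqrt3+\varepsilon$, and $|\partial_u^3w(x)|\le4$;*

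*(b) $|\langle\partial_uw(x),\partial_vw(y)\rangle|\le\varepsilon+C_0/|x-y|$ if $0<|x-y|\le R$.*

Part (b) is needed only in Section 5.

Put $d=n+1$ and $\eta=c\varepsilon$, where $c>0$ is a sufficiently small absolute constant. Define
$$L=1/\eta\ge200,\qquad r_j=RL^{j^2}\quad(j\ge0).$$
Then $r_{j+1}\ge200r_j$ and $\sum_jr_j/r_{j+1}\le2\eta$.

Fix an integer $K\ge1$. Let $P$ be a maximal subset of $B^d(r_K)$ with mutual distances at least $R$. We first construct $w$ on $B^n(r_K/2)$, with estimates independent of $K$.

### Step 1. A model in Hilbert space

Let $\mathcal H$ be the complex $L^2$ space of the standard Gaussian measure on $\mathbb R^d$, regarded as a real Hilbert space. Define $V\colon\mathbb R^d\to\mathcal H$ by $V(z)(\xi)=e^{i\langle z,\xi\rangle}$. Then
$$\langle V(z),V(z')\rangle=e^{-|z-z'|^2/2},\qquad\partial_u^jV(z)(\xi)=(i\langle u,\xi\rangle)^je^{i\langle z,\xi\rangle}.$$
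For unit $u$, the Gaussian moments give $|\partial_u^jV|=m_j$, where
$$(m_0,m_1,m_2,m_3)=(1,1,\sqrt3,\sqrt{15}).$$
By Hölder's inequality, the maps $(z,u)\mapsto\partial_u^jV(z)$, $j\le3$, are $C$-Lipschitz on $\mathbb R^d\times S^{d-1}$.

Let $j,l\le3$ and let $u,u'$ be unit vectors. The inner product $\langle\partial_u^jV(z),\partial_{u'}^lV(z')\rangle$ equals $e^{-|z-z'|^2/2}$ times a universal polynomial in $\langle z-z',u\rangle$, $\langle z-z',u'\rangle$ and $\langle u,u'\rangle$. Therefore

$$|\langle\partial_u^jV(z),\partial_{u'}^lV(z')\rangle|\le C/|z-z'|.\tag{2}$$

For $p\in P$, let $S_p\subset\mathcal H$ consist of the vectors
$$\partial_u^jV(z)\quad(0\le j\le3)\qquad\text{and}\qquad\partial_uV(z)\pm\partial_{u'}V(z'),$$
where $z,z'\in B(p,3R)$ and $|u|=|u'|=1$. This set is compact, and its elements have norm at most $4$. By (2),

$$|\langle s,s'\rangle|\le C/|p-p'|\qquad\text{if }s\in S_p,\ s'\in S_{p'},\ |p-p'|\ge12R.\tag{3}$$

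### Step 2. A random projection

Choose a finite-rank orthogonal projection $\Pi$ of $\mathcal H$ with $|s-\Pi s|\le\eta$ on $\bigcup_pS_p$. Let $A\colon\Pi\mathcal H\to\mathbb R^N$ be a standard Gaussian matrix. Put
$$\Xi=N^{-1/2}A\Pi,\qquad Z_p=\sup_{s\in S_p}\big|\,|\Xi s|-|s|\,\big|.$$
By (F3), $\gamma(\Pi S_p)\le CR\sqrt d$. So (F2) gives, for $C_0$ large,
$$\mathbb EZ_p\le\eta+CR\sqrt{d/N}\le2\eta.$$
Call $p$ *bad* if $Z_p>3\eta$.

Let $P_0$ be the set of bad points, and define
$$P_{j+1}=\{p\in P_j:\ \text{there is }p'\in P_j\text{ with }5r_j<|p-p'|\le r_{j+1}\}.$$

**Lemma 2.** *If $C_0$ is large enough, then $P_K=\emptyset$ with positive probability.*

*Proof.* A *$0$-tree* with root $p\in P$ is the set $\{p\}$. A *$(j+1)$-tree* with root $p$ is the union of two $j$-trees with roots $p$ and $p'$, where $5r_j<|p-p'|\le r_{j+1}$. By induction, each point of $P_j$ is the root of a $j$-tree of bad points.

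A $j$-tree lies within distance $r_1+\dots+r_j\le2r_j$ of its root. The two halves of a $(j+1)$-tree are therefore more than $r_j$ apart. So a $K$-tree $T$ has $t=2^K$ points. Given $p\in T$, the other points of $T$ fall into groups indexed by $i=0,\dots,K-1$. Group $i$ has $2^i$ points, all at distance more than $r_i$ from $p$.

*The probability that a given tree is bad.* Choose any vectors $s_p\in S_p$ for $p\in T$. By (3), each row of their Gram matrix has absolute sum at most
$$16+16+\sum_{i\ge1}2^iC/r_i\le\Lambda,$$
where $\Lambda$ is absolute. The Gram matrix thus has operator norm at most $\Lambda$. For every linear map $E\colon\Pi\mathcal H\to\mathbb R^N$, it follows that
$$\sum_{p\in T}|E\Pi s_p|\le\sqrt t\,\Big(\sum_{p\in T}|E\Pi s_p|^2\Big)^{1/2}\le\sqrt{t\Lambda}\,\|E\|_{\rm HS}.$$
Hence $\sum_{p\in T}Z_p$ is a $\sqrt{t\Lambda/N}$-Lipschitz function of $A$. Its mean is at most $2t\eta$. By (F1),

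$$\mathbb P(\text{all points of }T\text{ are bad})\le\exp\big(-tN\eta^2/2\Lambda\big).\tag{4}$$

*The number of trees.* By volume comparison, for $j\ge1$ a ball of radius $r_j$ contains at most $(3r_j/R)^d\le L^{2j^2d}$ points of $P$. Let $b_j$ be the largest number of $j$-trees with a given root. Then $b_0=1$ and $b_j\le b_{j-1}^2L^{2j^2d}$. Therefore
$$\log_Lb_K\le2dt\sum_{j\ge1}j^22^{-j}=12dt.$$
There are at most $L^{2K^2d}\le L^{4dt}$ possible roots. So there are at most $L^{16dt}$ $K$-trees.

By (4), the union bound proves the lemma as soon as $N\eta^2>32\Lambda d\log L$. This holds for $C_0$ large, independently of $K$. ∎

Fix a matrix $A$ for which $P_K=\emptyset$.

### Step 3. A graph that avoids the bad points

**Lemma 3.** *There is a smooth function $\tau\colon\mathbb R^n\to[0,r_K/2]$, with $\|D^l\tau\|\le C\eta$ for $l=1,2,3$, whose graph is at distance more than $R$ from every bad point.*

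*Proof.* For $0\le j<K$, choose a maximal subset $Y_j\subset P_j\setminus P_{j+1}$ with mutual distances greater than $5r_j$. By the definition of $P_{j+1}$, these distances are in fact greater than $r_{j+1}$.

Since $P_K=\emptyset$, each bad point lies within $5r_j$ of $Y_j$ for some $j$. It therefore suffices to make the graph avoid the balls $B(p,6r_j)$, $p\in Y_j$. Write $p=(x_p,h_p)\in\mathbb R^n\times\mathbb R$.

Starting from $\tau_K=0$, we construct $1$-Lipschitz functions $\tau_{K-1},\dots,\tau_0$ such that

$$|\tau_j(x_p)-h_p|\ge20r_j\qquad(p\in Y_j).\tag{5}$$

Given $\tau_{j+1}$, call $p\in Y_j$ *active* if $|\tau_{j+1}(x_p)-h_p|\le20r_j$. Distinct active points satisfy
$$r_{j+1}<|p-p'|\le2|x_p-x_{p'}|+40r_j,$$
so $|x_p-x_{p'}|>r_{j+1}/4$.

Take a radial cutoff $0\le\chi\le1$, supported in $B^n$, with $\chi(0)=1$. Set
$$\tau_j(x)=\tau_{j+1}(x)+40r_j\sum_{p\text{ active}}\chi\Big(\frac{8(x-x_p)}{r_{j+1}}\Big).$$
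The bumps in this sum have disjoint supports. Hence, for $l=1,2,3$,
$$\|D^l\tau_j\|\le C\sum_{i\ge j}r_i/r_{i+1}\le C\eta.$$
In particular, $\tau_j$ is $1$-Lipschitz when $c$ is small.

Inequality (5) is clear if $p$ is active. It is also clear if $x_p$ lies outside the supports of the new bumps. Otherwise, $|x_p-x_{p'}|\le r_{j+1}/8$ for some active $p'\ne p$. Then
$$|h_p-h_{p'}|>\tfrac78r_{j+1},\qquad|\tau_j(x_p)-h_{p'}|\le\tfrac18r_{j+1}+60r_j.$$
Since $r_{j+1}\ge200r_j$, (5) follows in this case too.

Put $\tau=\tau_0$. For each $j\le K$,
$$0\le\tau-\tau_j\le40\sum_{i<j}r_i\le r_j/2.$$
The case $j=K$ gives the claimed range of $\tau$. For $p\in Y_j$ we get $|\tau(x_p)-h_p|\ge19r_j$. If the graph met $B(p,6r_j)$, the Lipschitz bound would give $|\tau(x_p)-h_p|\le12r_j$. So the graph avoids these balls. ∎

### Step 4. Completion of the proof of Proposition 1

Put $G=\Xi\circ V$, $\sigma(x)=(x,\tau(x))$ and $w_K=G\circ\sigma$.

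Suppose $|x|\le r_K/2$. Then $\sigma(x)\in B^d(r_K)$, so $\sigma(x)$ is within $R$ of some $p\in P$. By Lemma 3, $p$ is not bad. Thus, for $z\in B(p,3R)$ and unit $u\in\mathbb R^d$,
$$\big|\,|\partial_u^jG(z)|-m_j\big|\le3\eta\qquad(0\le j\le3).$$
The identity $4\langle a,b\rangle=|a+b|^2-|a-b|^2$ and (2) also give
$$|\langle\partial_uG(z),\partial_{u'}G(z')\rangle|\le C\eta+C/|z-z'|\qquad(z,z'\in B(p,3R)).$$

If $|x-y|\le R$, then $\sigma(y)\in B(p,3R)$ and $|\sigma(x)-\sigma(y)|\ge|x-y|$. For such $y$ and unit $u\in\mathbb R^n$, the chain rule and Lemma 3 give
$$\big|\partial_u^jw_K(y)-(\partial_{(u,0)}^jG)(\sigma(y))\big|\le C\eta\qquad(j\le3).$$
Consequently, for $|x|\le r_K/2$, $0<|x-y|\le R$ and $j\le3$,

$$\big|\,|\partial_u^jw_K(x)|-m_j\big|\le C\eta,\qquad|\langle\partial_uw_K(x),\partial_vw_K(y)\rangle|\le C\eta+\frac C{|x-y|}.\tag{6}$$

Convolve each $w_K$ with one fixed smooth probability density supported in $B^n(\eta)$. On $B^n(r_K/2-1)$, this preserves the upper bounds on $|\partial_u^jw_K|$. It changes the first derivatives there by at most $C\eta$.

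On any compact set, each derivative of the convolved maps is bounded uniformly for large $K$. A subsequence therefore converges in $C^\infty_{\rm loc}(\mathbb R^n)$. Divide the limit by $1+C\eta$, so that it takes values in $B^N$. By (6), the resulting map satisfies (a) and (b), provided $c$ is chosen small and then $C_0$ large. ∎

### Proof of Theorem A

Let $f\colon X\to\mathbb R^{2n}$ be a Whitney embedding. Apply Proposition 1 in dimension $2n$, with $R=1$ and accuracy $\varepsilon'=\varepsilon/20$, to obtain $w$.

Give $X$ the metric induced by $\lambda f$. In this metric the Hessian of $\lambda f$ is $O(1/\lambda)$ as $\lambda\to\infty$. By (1),
$$\operatorname{curv}(w\circ\lambda f)\le\frac{\sqrt3+\varepsilon'+O(1/\lambda)}{(1-\varepsilon')^2}<\sqrt3+\frac\varepsilon2$$
for large $\lambda$.

Shrink the image slightly into the open ball. Since $N\ge2n+1$, an arbitrarily $C^2$-small perturbation is an embedding.

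For the bound on $\mathcal D(n,N)$, restrict $w$ to $\mathbb R^n$ and precompose with a dilation. ∎

## 4. Rolling up a slab

**Lemma 4.** *There are absolute constants $C_1,Q_0\ge1$ with the following property. If $m\ge1$ and $1\le b\le\max(1,m/C_1)$, there is an orientation-preserving $Q_0$-regular map $\Phi\colon\mathbb R^b\times B^m\to B^{b+m}$.*

*Proof.* For $b=1$, take
$$\Phi(y,z)=\tfrac13\big((2+z_1)\sin y,\ (2+z_1)\cos y,\ z_2,\dots,z_m\big).$$

Otherwise $m\ge C_1b$. For $C_1$ large, Proposition 1 with $\varepsilon=\frac12$ and $R=1$ gives a map $w\colon\mathbb R^b\to B^m$. Write $W=Dw(y)$ and define
$$\Phi_0(y,z)=\big(-W^{\mathsf T}z,\ w(y)+z\big).$$
Then
$$D\Phi_0(y,0)=\begin{pmatrix}0&-W^{\mathsf T}\\ W&I\end{pmatrix}.$$
Its determinant is $\det(W^{\mathsf T}W)>0$. Its inverse sends $(\xi,\zeta)$ to $(v,\zeta-Wv)$, where $v=(W^{\mathsf T}W)^{-1}(\xi+W^{\mathsf T}\zeta)$. The singular values of $W$ lie in $[\frac12,\frac32]$, so the matrix and its inverse have norm at most $C$.

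For $|z|\le1$, the bounds on $w$ and its first three derivatives give
$$|\Phi_0|\le4,\qquad\|D\Phi_0(y,z)-D\Phi_0(y,0)\|\le C|z|,\qquad\|D^2\Phi_0\|\le C.$$
So $\Phi(y,z)=\frac14\Phi_0(y,\rho z)$ works for a small absolute constant $\rho>0$. ∎

**Proposition 5.** *For $1\le a<N$, there is an orientation-preserving $C(N/a)^C$-regular map*
$$\Psi\colon\mathbb R^{N-a}\times B^a\to B^N.$$
*It is homotopic through immersions to the inclusion of $\mathbb R^{N-a}\times B^a$ in $\mathbb R^N$.*

*Proof.* Put $a_0=a$ and $a_{i+1}=\min\{N,\ a_i+\max(1,\lfloor a_i/C_1\rfloor)\}$. Taking the product of an identity map with the map of Lemma 4 gives a $Q_0$-regular map
$$\mathbb R^{N-a_i}\times B^{a_i}\to\mathbb R^{N-a_{i+1}}\times B^{a_{i+1}}.$$
We have $a_{i+1}\ge\min\{N,(1+\frac1{2C_1})a_i\}$. So the sequence reaches $N$ after $J\le1+C\log(N/a)$ steps. The composite $\Psi$ is $(2Q_0)^J$-regular, which is the stated bound.

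The domain is convex and contains $0$. The immersions $z\mapsto(\Psi(tz)-\Psi(0))/t$ therefore join a translate of $\Psi$ to the linear map $D\Psi(0)$. This map lies in the connected group $GL^+(N,\mathbb R)$. ∎

Take $N=n+k$ and $a=k$. Restricting $\Psi$ to $\mathbb R^n\times\{0\}$ and precomposing with a dilation proves the bound on $\mathcal D(n,n+k)$ in Theorem B.

## 5. Corrugation with an arbitrary normal bundle

Fix an immersion $f\colon X^n\to\mathbb R^N$ of a closed manifold, with $N=n+k$. Let $\nu_x\subset\mathbb R^N$ be its normal space at $x$, and put $M=N/k$. Call a quantity *controlled* if it is at most $CM^C$.

To use Proposition 5, we must first deform $f$ into a slab with $N/a$ controlled. The next lemma supplies the data for this deformation.

**Lemma 6.** *There exist an integer $1\le a\le k$ and a number $Q\ge1$, with $N/a$ and $Q$ controlled, together with*

- *a smooth family of linear maps $G_x\colon\mathbb R^m\to\nu_x$ of norm at most $1$, for some $m$,*
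- *a smooth map $w\colon\mathbb R^a\to\mathbb R^m$,*
- *a finite open cover $\{U_i\}$ of $X$ and smooth maps $\vartheta_i\colon\mathbb R^a\to\mathbb R^a$,*

*such that:*

*(i) the maps $w,\vartheta_i$ and their first two derivatives are bounded by $Q$;*

*(ii) for every $x\in U_i$ and $y\in\mathbb R^a$, either $D\vartheta_i(y)=I$, or $|G_x\partial_vw(y)|\ge|v|/Q$ for all $v\in\mathbb R^a$.*

*Proof.* Define the controlled quantities
$$q=\lfloor2M\rfloor,\quad s=17q,\quad r=C_0s,\quad R=6rs,\quad H=C_0R^2s^2\log(2s).$$

**Case 1: $\lceil k/2\rceil\ge H$.** Put $m=\lceil k/2\rceil$ and $a=\lfloor m/H\rfloor$. Then $N/a\le4HM$ and $m>q$. Let $w\colon\mathbb R^a\to B^m$ be given by Proposition 1, with this $R$ and $\varepsilon=1/s$.

*The maps $G_x$.* Linear maps $\mathbb R^m\to\mathbb R^k$ with kernel of dimension $j\ge1$ form a submanifold of codimension $j(k-m+j)\ge jk/2$. By transversality, there is a smooth family $G^0_x\colon\mathbb R^m\to\nu_x$ with $\dim\ker G^0_x\le2n/k\le q$ everywhere.

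By compactness, the $(q+1)$-st smallest singular value of $G_x^0$ is at least some $\mu>0$ for all $x$. Set
$$G_x=G^0_x\big((G^0_x)^{\mathsf T}G^0_x+\mu^2I\big)^{-1/2}.$$
Then $\|G_x\|\le1$, and all but at most $q$ singular values of $G_x$ are at least $1/\sqrt2$. So for each $x$ there is an orthogonal projection $\pi_x$ of rank $q$ with

$$|G_x\xi|^2\ge\tfrac12\big(|\xi|^2-|\pi_x\xi|^2\big).\tag{7}$$

We do not need $\pi_x$ to be continuous in $x$.

*The exceptional set.* Fix $x$, and put
$$\Sigma_x=\{y:\ |\pi_x\partial_vw(y)|\ge\tfrac12\text{ for some unit }v\},\qquad U_x=\{x':\ \|G_{x'}-G_x\|<\tfrac15\}.$$
If $y\notin\Sigma_x$ and $|v|=1$, then (7) gives $|G_x\partial_vw(y)|\ge\frac12$. Hence

$$|G_{x'}\partial_vw(y)|\ge\tfrac14\qquad(x'\in U_x,\ y\notin\Sigma_x,\ |v|=1).\tag{8}$$

We claim that $\Sigma_x$ does not contain $s$ points with all mutual distances in $[r,R]$. Suppose that $y_1,\dots,y_s$ are such points. Choose unit vectors $v_j$ so that $\xi_j=\partial_{v_j}w(y_j)$ satisfies $|\pi_x\xi_j|\ge\frac12$. By Proposition 1, the Gram matrix of the $\xi_j$ has norm at most
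$$(1+\varepsilon)^2+s(\varepsilon+C_0/r)\le4.$$
Thus $\sum_j\langle\xi_j,e\rangle^2\le4$ for every unit vector $e$. Summing over an orthonormal basis of the range of $\pi_x$ gives
$$s/4\le\sum_j|\pi_x\xi_j|^2\le4q.$$
This contradicts $s=17q$ and proves the claim.

*The maps $\vartheta_x$.* Take a maximal subset of $\Sigma_x$ with mutual distances at least $r$. Join two of its points when their distance is at most $6r$. A component of this graph with at least $s$ vertices would contain a connected set of exactly $s$ vertices. That set would have diameter at most $R$, contrary to the claim. So each component $Z$ has fewer than $s$ vertices and diameter at most $R$.

Choose a vertex $y_Z$ in each component. Let $0\le\psi\le1$ be a radial cutoff, equal to $1$ on $B^a(2)$ and supported in $B^a(3)$. Define
$$\chi_Z(y)=1-\prod_{z\in Z}\Big(1-\psi\Big(\frac{y-z}r\Big)\Big),\qquad\vartheta_x(y)=\sum_Z\chi_Z(y)\,(y-y_Z).$$
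The supports of the $\chi_Z$ are disjoint and locally finite. Near each point of $\Sigma_x$, one of the $\chi_Z$ equals $1$. Hence $D\vartheta_x=I$ on $\Sigma_x$.

Since $s\le r$, the first two derivatives of $\chi_Z$ are bounded by $C$. So $\vartheta_x$ and its first two derivatives are bounded by $CR$.

Choose a finite subcover of $\{U_x\}$, with the corresponding maps $\vartheta_x$. By (8), properties (i) and (ii) hold with $Q=CR$.

**Case 2: $\lceil k/2\rceil<H$.** Now $N=Mk\le2MH$ is itself controlled. Take $a=1$ and $m=N$, and let $G_x$ be the orthogonal projection onto $\nu_x$.

Index the standard basis $e_i$ of $\mathbb R^N$ by integers modulo $N$. Since $\sum_i|G_xe_i|^2=k\ge1$ and $N\ge2$, the sets $U_i=\{x:|G_xe_i|>1/N\}$ cover $X$.

Fix a smooth function $\beta$ supported in $(-\frac14,\frac34)$, with $\beta'=1$ on $[0,\frac12]$. Fix also a smooth probability density $\omega$ supported in $[0,\frac12]$. Define
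$$w(y)=\sum_{l\in\mathbb Z}\beta(y-l)e_l,\qquad\vartheta_i(y)=\int_0^y\Big(1-N\sum_{l\in\mathbb Z}\omega(t-i-lN)\Big)dt.$$
These maps are $N$-periodic, with $C^2$ norms at most $CN$. Wherever $\vartheta_i'\ne1$, we have $w'=e_i$. Thus (i) and (ii) hold with $Q=CN$. ∎

## 6. Proof of Theorem B

Use the data of Lemma 6, and let $\{\rho_i\}$ be a smooth partition of unity subordinate to $\{U_i\}$. Put
$$\Theta_x(y)=\sum_i\rho_i(x)\vartheta_i(y)\in\mathbb R^a,\qquad\Gamma_x(y)=4Q^2G_xw(y)\in\nu_x.$$
These maps and their first two $y$-derivatives are bounded by $Q_1=4Q^3$.

For $x\in U_i$, we have $|v-D\vartheta_i(y)v|\le\frac12|D\Gamma_x(y)v|$. Indeed, by (ii), either the left side vanishes, or it is at most $2Q|v|$ while $|D\Gamma_x(y)v|\ge4Q|v|$. Averaging with the weights $\rho_i(x)$ gives

$$|v-D\Theta_x(y)v|\le\tfrac12|D\Gamma_x(y)v|\qquad\text{for all }x,y,v.\tag{9}$$

**Deformation into a slab.** Write $f=(f_1,h)\in\mathbb R^{N-a}\times\mathbb R^a$. For large $\lambda$, define
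$$F_\lambda(x)=\big(\lambda f_1(x),\ \Theta_x(\lambda h(x))\big)+\Gamma_x(\lambda h(x)).$$
Let $g_\lambda$ be the metric induced by $\lambda f$. Below, the constants in $O(1/\lambda)$ may depend on all the data fixed so far, but not on $\lambda$.

In the metric $g_\lambda$, the first two derivatives of $x\mapsto\rho_i(x)$ and $x\mapsto G_x$ are $O(1/\lambda)$. So is the Hessian of $\lambda f$.

Let $u$ be a $g_\lambda$-unit vector at $x$. Evaluate all $y$-derivatives at $y=\lambda h(x)$, and put
$$e=\lambda\,df(u),\qquad v=\lambda\,dh(u),\qquad\zeta=D\Gamma_xv.$$
Then $|e|=1$, $|v|\le1$ and $\zeta\perp e$. Differentiation gives
$$dF_\lambda(u)=e+\zeta-(0,\ v-D\Theta_xv)+O(1/\lambda),$$
$$\nabla^2F_\lambda(u,u)=(0,\ \partial_v^2\Theta_x)+\partial_v^2\Gamma_x+O(1/\lambda).$$
By (9), for $0\le t\le1$ the derivative of $(1-t)\lambda f+tF_\lambda$ along $u$ has norm at least
$$\sqrt{1+t^2|\zeta|^2}-\tfrac12t|\zeta|-O(1/\lambda)\ \ge\ \tfrac12-O(1/\lambda).$$
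So, for all large $\lambda$, the map $F_\lambda$ is an immersion regularly homotopic to $f$. The same formulas show that it is $4Q_1$-regular with respect to $g_\lambda$.

The $\mathbb R^a$-component of $F_\lambda$ has norm at most $2Q_1$. Hence $F_\lambda/(2Q_1)$ is an $8Q_1^2$-regular map into $\mathbb R^{N-a}\times B^a$.

**Rolling up.** With $\Psi$ from Proposition 5, put
$$\widehat F_\lambda=\Psi\circ\frac{F_\lambda}{2Q_1}\colon X\to B^N.$$
This map is regularly homotopic to $f$. Since $N/a$ and $Q_1$ are controlled, it is $Q_2$-regular for a controlled $Q_2$ independent of $\lambda$.

**Approximation.** Choose a smooth map $\varphi_1$ with $|\varphi_1-\varphi|\le\delta/2$, and set
$$F=\varphi_1+\tfrac\delta2\widehat F_\lambda.$$
Then $|F-\varphi|\le\delta$. The first two $g_\lambda$-derivatives of $\varphi_1$ tend to zero as $\lambda\to\infty$. So, for large $\lambda$, the maps $t\varphi_1+\frac\delta2\widehat F_\lambda$, $0\le t\le1$, are all immersions. For large $\lambda$, (1) also gives
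$$\operatorname{curv}(F)\le3Q_2^4/\delta\le CM^\alpha/\delta$$
with absolute constants $C,\alpha$. Since $M=1+n/k$, this proves the theorem. ∎

## 7. Proof of Corollary C

**(1)** By Whitney's theorem, $X$ immerses in $\mathbb R^{2n-1}$. Theorem B with $k=n-1$, $\varphi=0$ and $\delta=\frac12$ gives an immersion $F\colon X\to B^{2n-1}(\frac12)$ with curvature at most $C$. A $C^2$-small perturbation in $\mathbb R^{2n+1}$ is an embedding.

Now suppose that $X$ is oriented and $n\ge4$ is even. We use a standard parity argument (compare [SS]). After a small perturbation in $\mathbb R^{2n-1}$, the immersion $F$ is self-transverse and has no triple points. The set
$$\Delta=\{(x,x'):\ x\ne x',\ F(x)-F(x')=0\}$$
is a closed $1$-manifold, oriented as a transverse zero set.

Exchanging $x$ and $x'$ preserves the orientation of $X\times X$. It acts on the target $\mathbb R^{2n-1}$ by $-I$. So it reverses the orientation of $\Delta$. An orientation-reversing diffeomorphism of a circle has a fixed point, and the exchange has none. It therefore permutes the components of $\Delta$ in pairs.

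Since there are no triple points, the first projection maps these components to disjoint compact subsets of $X$. Choose a smooth function $b$ on $X$ that equals $0$ on one subset of each pair and $1$ on the other. For small $t>0$, the map $(F,tb)$ is an embedding in $B^{2n}$ with curvature at most $C+1$.

**(2)** The torus immerses in $\mathbb R^{n+1}$, so Theorem B gives the upper bound.

For the lower bound, let $T^n\to B^{n+k}$ have curvature $\kappa$. Give the ball the unit round metric $e^{2\psi}g_{\rm Eucl}$, where $e^\psi=2/(1+|x|^2)$. On the ball, $e^\psi\ge1$ and $|\nabla\psi|\le1$. The normal curvatures in the new metric are therefore at most $e^{-\psi}(\kappa+|\nabla\psi|)\le\kappa+1$.

Summing over $k$ orthonormal normal directions gives $|\mathrm{II}|^2\le kn(\kappa+1)^2$ in this metric. By the Gauss equation,
$$\mathrm{Sc}\ge n(n-1)-kn(\kappa+1)^2.$$
The torus admits no metric of positive scalar curvature [GL]. Hence $(\kappa+1)^2\ge(n-1)/k$.

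**(3)** We use Gromov's tube construction [G3, §3]. A product of spheres immerses in $\mathbb R^{n+k+1}$ with trivial normal bundle. Regular homotopy preserves the normal bundle. So Theorem B gives an immersion into the unit ball with trivial normal bundle and curvature $\kappa\le C(1+n/k)^\alpha$.

Its normal sphere bundle of radius $\rho=1/(2\kappa)$ is an immersed copy of $X\times S^k$. Up to sign, its principal curvatures are $1/\rho$ and numbers $\mu/(1-\rho\mu)$ with $|\mu|\le\kappa$. All have absolute value at most $2\kappa$. This hypersurface lies in the ball of radius $1+\rho$. Rescaling it into the unit ball gives curvature at most $2\kappa+1$. ∎
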